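# Small-time global exact controllability and global rapid stabilization of the periodic Benjamin–Ono equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Benjamin–Ono equation on the circle with a mass-preserving control supported in an arbitrary nonempty open set. We prove that any two states in $H^s$, $s>-1/2$, with the same mean can be joined exactly in any prescribed time. For every $\lambda>0$ we also construct a localized, time-independent feedback under which all $L^2$ solutions decay at rate $\lambda$, with a constant independent of the data. The decay also holds in every $H^s$, $s\ge0$. The proofs combine the nonlocality of the dispersion with Birkhoff coordinates.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. We write $[h]$ for the mean of $h$ and put $\langle g,h\rangle=[gh]$. The space $H^s_0$ consists of the real mean-zero elements of $H^s(\mathbb T)$, with norm $\|h\|_s^2=\sum_{n\neq0}|n|^{2s}|\hat h_n|^2$. We write $\|h\|=\|h\|_0$ and $H^\infty_0=\bigcap_sH^s_0$. The Hilbert transform $\mathcal H$ and the operator $|D|$ have symbols $-i\operatorname{sgn}n$ and $|n|$.

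Fix a nonempty open set $\omega\subset\mathbb T$. We study
$$
u_t+\mathcal Hu_{xx}+uu_x=f, \tag{1}
$$
where the control $f(t)$ has mean zero and is supported in $\omega$.

### Previous results

Linares and Ortega [LO] controlled and stabilized the linearized equation. Linares and Rosier [LR] obtained the first results for (1):

- semi-global exponential stabilization in $L^2$ of vanishing-viscosity solutions;
- local exponential stabilization in $H^s$, $1/2<s\le2$;
- exact controllability of small data in $H^s$, $1/2<s\le2$, with controls in $L^2_tH^{s-1/2}$.

To my knowledge, the strongest later results are those of Laurent, Linares and Rosier [LLR, Theorems 1.1 and 1.2]:

- small $L^2$ data are exactly controllable in any time;
- $L^2$ data of size $R$ are exactly controllable in a sufficiently large time $T(R)$;
- a localized damping gives exponential decay in $L^2$, with rate and constant depending on the size of the data.

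Recently, Zhao [Z] studied approximate controllability with a two-dimensional control input. The uncontrolled equation is well posed in $H^s$ exactly when $s>-1/2$ [GKT1].

### New results

As usual for this equation, rough solutions are defined as limits of smooth ones. Given $f\in C([0,T];H^s_0)$, we call $u\in C([0,T];H^s)$ a *solution* of (1) if there are $u_j\in C^1([0,T];C^\infty(\mathbb T))$, all of mean $[u(0)]$, such that
$$
u_j\to u,\qquad \partial_tu_j+\mathcal H\partial_x^2u_j+u_j\partial_xu_j\to f\qquad\text{in }C([0,T];H^s).
$$
Section 2 shows that for $s\ge0$ such a solution is determined by $u(0)$ and $f$, and satisfies (1) in distributions. For $f=0$ and any $s>-1/2$, the solutions are exactly those of [GKT1].

**Theorem 1.** *Let $s>-1/2$ and $T>0$. For all real $u_0,u_1\in H^s(\mathbb T)$ with $[u_0]=[u_1]$, there is a control $f\in C([0,T];H^s_0)$, compactly supported in $(0,T)\times\omega$, for which (1) has a solution $u\in C([0,T];H^s)$ with*
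$$u(0)=u_0,\qquad u(T)=u_1.$$
*If $s\ge0$, then $u$ is the unique solution with initial value $u_0$ and control $f$.*

**Theorem 2.** *Let $\mu\in\mathbb R$ and $\lambda>0$. There is a map $F$, the sum of a linear and a quadratic map, which is continuous from $H^s_0$ to $H^{s-1}_0$ for every $s\ge0$ and whose values are supported in a fixed compact subset of $\omega$, such that the problem*
$$u_t+\mathcal Hu_{xx}+uu_x=F(u-\mu),\qquad u(0)=u_0\in\mu+H^0_0,$$
*has the following properties.*

*(i) For $u_0\in H^2$ it has a unique solution in $C([0,\infty);H^2)\cap C^1([0,\infty);L^2)$. The solution map extends by continuity to $\mu+H^0_0$ and yields distributional solutions. It is continuous from $\mu+H^s_0$ to $C([0,T];H^s)$ for all $s\ge0$ and $T>0$.*

*(ii) There is $C=C(\omega,\mu,\lambda)$ such that, for all $u_0\in\mu+H^0_0$ and $t\ge0$,*
$$\|u(t)-\mu\|\le Ce^{-\lambda t}\|u_0-\mu\|.$$

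*(iii) If $s\ge0$, $u_0\in\mu+H^s_0$ and $\|u_0-\mu\|\le R$, then*
$$\|u(t)-\mu\|_s\le C_{s,R}\,e^{-\lambda t}\|u_0-\mu\|_s .$$

Theorem 1 removes the large-time restriction of [LLR], so it is new already in $L^2$. It also covers the whole well-posedness range, and the control is as regular as the data, as asked for in [LR]. The controls in [LR, LLR] have the form $a_0(h-\int a_0h)$, where $a_0\geq0$ is smooth and $\{a_0>0\}=\omega$. Ours have this form with $h=f/a_0$.

Theorem 2 replaces semi-global stabilization by global stabilization at an arbitrary rate.

Two limitations should be stated. For $-1/2<s<0$, Theorem 1 gives a controlled trajectory, but I do not claim uniqueness for the forced Cauchy problem. Also, the feedback in Theorem 2 differs from that of [LR], so the uniqueness of their vanishing-viscosity solutions is not addressed.

### Method and credit

Add to the unknown a function $\xi$ supported in $\omega$. All new nonlinear terms are then supported in $\omega$, and the control can cancel them. The remaining term $\mathcal H\xi_{xx}$ is nonlocal and can approximate any force outside $\omega$.

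This is a Runge approximation property of the kind known for linear nonlocal equations [DSV, RS]. We derive it by the unique continuation argument of [LR]. Shifting the unknown is a device from the Agrachev–Sarychev method [AS].

For exact control we use the Birkhoff coordinates of Gérard, Kappeler and Topalov. Gassot [Ga] used these coordinates for a damped Benjamin–Ono equation. Separate control of high frequencies appears, for wave equations, in [DL].

## 2. The forced equation in Birkhoff coordinates

Let $\mu=[u]$ and $v(t,x)=-\frac12(u(t,-x)-\mu)$. Replace $\omega$ by $-\omega$ and $f$ by $-\frac12f(t,-x)$. Then (1) becomes
$$
v_t=X(v)+f,\qquad X(v)=Av-\partial_x(v^2),\qquad A=\partial_x|D|+\mu\partial_x. \tag{2}
$$
The operator $A$ is skew-adjoint, with symbol $i\ell_n$, where $\ell_n=n|n|+\mu n$. We call $(v,f)$ an *$H^s$-trajectory* if it solves (2) in the sense of the introduction.

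Let $P_N$, $Q_N$ and $\Pi_\pm$ be the projections onto the frequencies $|n|\le N$, $|n|>N$ and $\pm n>0$. We use two elementary facts. First,
$$
\big|\,n|n|-m|m|\,\big|\ge\tfrac12|n-m|\,(|n|+|m|). \tag{3}
$$
Second, an operator whose Fourier matrix is $O((1+|n-m|)^{-p})$ for every $p$ is bounded on every $H^s_0$. This follows from the inequalities of Peetre and Young.

### Quoted results

Let $\zeta_n(v)$, $n\ge1$, be the Birkhoff coordinates of [GK, GKT1]. Define
$$
\Psi(v)=-2\operatorname{Re}\sum_{n\ge1}\sqrt n\,\zeta_n(v)e^{inx},\qquad
b_n(z)=\operatorname{sgn}(n)\sum_{k\ne0}\min\Big(1,\frac{|n|}{|k|}\Big)|\hat z_k|^2 .
$$
In this notation, the results we use are the following.

**(B1)** For every $s>-1/2$, $\Psi$ is a real analytic diffeomorphism of $H^s_0$ [GKT2, Theorem 1.1].

**(B2)** One has $\|\Psi(v)\|=\|v\|$ on $H^0_0$. For $s>-1/2$, the global flow of $v_t=\partial_x|D|v-\partial_x(v^2)$ on $H^s_0$ is given, in terms of $z=\Psi(v)$, by
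$$\hat z_n(t)=e^{it(n|n|-b_n(z(0)))}\,\hat z_n(0)$$
[GK, GKT1].

**(B3)** Let $\Psi_0(v)=\Pi_+(e^{-i\partial_x^{-1}v}v)+\Pi_-(e^{i\partial_x^{-1}v}v)$, a form of Tao's gauge transform. For $k>1/2$, the map $\Psi-\Psi_0$ is continuous from $H^k_0$ to $H^{k+1}_0$ [GKT3, Theorem 3].

**(B4)** $\Psi$ commutes with translations, $\Psi(0)=0$, and $d\Psi(0)=\mathrm{Id}$.

Property (B4) can be read off from the definition $\zeta_n=[\bar f_n]/\sqrt{\kappa_n}$. Here the $f_n$ are the unit eigenfunctions of the Lax operator, with eigenvalues $\lambda_n$. They are normalized by $[f_0]>0$ and $[e^{ix}f_{n-1}\bar f_n]>0$, and $\kappa_n$ depends only on the spectrum. Translating $v$ by $\tau$ replaces $f_n$ by $e^{-in\tau}f_n(\cdot+\tau)$. Moreover $\lambda_n[\bar f_n]=-[v\bar f_n]$, and $(\lambda_n,f_n,\kappa_n)=(n,e^{inx},1/n)$ at $v=0$.

Put $\Omega_n(z)=\ell_n-b_n(z)$. This symbol is real, odd in $n$, and depends only on the moduli $|\hat z_k|$. From the definition,
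$$
|b_n(z)|\le\|z\|^2,\qquad |b_n(z)-b_m(z)|\le|n-m|\,\|z\|_{-1/2}^2. \tag{4}
$$
We write $b(z)$ and $\Omega(z)$ for the corresponding Fourier multipliers. Differentiating the flow in (B2) and the translations in (B4) gives
$$
d\Psi(v)X(v)=i\Omega(\Psi(v))\Psi(v),\qquad v\in H^\infty_0. \tag{5}
$$

**Lemma 3.** *Let $s>-1/2$ and $v,f\in C([0,T];H^s_0)$. Then $(v,f)$ is an $H^s$-trajectory if and only if $z=\Psi(v)$ satisfies, in each Fourier mode,*
$$
z_t=i\Omega(z)z+d\Psi(v)f. \tag{6}
$$

*Proof.* For smooth pairs, (6) follows from (5). Its integrated form passes to the limit in each mode, by (B1) and the continuity of $b_n$ on $H_0^{-1/2}$.

Conversely, assume (6). Set
$$
\tau_j(t)=\int_0^t\|Q_jz\|_{-1/2}^2\,dt',\qquad z^j=e^{\tau_j\partial_x}P_jz,\qquad v_j=\Psi^{-1}(z^j).
$$
Then $v_j\in C^1([0,T];H^k_0)$ for every $k$. For $|n|\le j$ we have $\Omega_n(z^j)=\Omega_n(z)+n\tau_j'$. Hence (5) and (6) give
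$$
d\Psi(v_j)\big(\partial_tv_j-X(v_j)\big)=z^j_t-i\Omega(z^j)z^j=e^{\tau_j\partial_x}P_j\,d\Psi(v)f .
$$
The paths $z$ and $d\Psi(v)f$ have compact range in $H^s_0$, and $\tau_j\to0$ uniformly. By (B1), $v_j\to v$ and $\partial_tv_j-X(v_j)\to f$ in $C([0,T];H^s_0)$. ∎

Lemma 3 shows that trajectories can be concatenated when their states and controls match at the junction. If $f=0$, then (6) conserves each $|\hat z_n|$, so we recover the flow of [GKT1].

For $s\ge0$, equation (6) reads
$$
z_t=Az-ib(z)z+d\Psi(\Psi^{-1}z)f .
$$
The map $b:H^0_0\to\ell^\infty$ is continuous and quadratic. So the terms after $Az$ are locally Lipschitz in $(z,f)\in H^s_0\times H^s_0$. Duhamel's formula and Gronwall's lemma give the following statement.

**(W)** *Let $s\ge0$. The forced Cauchy problem has a unique maximal $H^s$-trajectory. If it exists on $[0,T]$, then so do the trajectories with nearby $(v(0),f)\in H^s_0\times C([0,T];H^s_0)$, and they depend continuously on these data.*

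For $s\ge0$, passing to the limit in the definition shows that trajectories satisfy (2) in distributions and obey
$$
\tfrac12\tfrac{d}{dt}\|v\|^2=\langle f,v\rangle. \tag{7}
$$
Finally, a solution of (2) in $C([0,T];H^{s+2}_0)\cap C^1([0,T];H^s_0)$ is an $H^s$-trajectory: take $v_j=P_jv$.

## 3. Approximate controllability from nonlocality

Fix an open arc $I$ with $\bar I\subset\omega$ and $\bar I\ne\mathbb T$. Call a trajectory on $[0,T]$ *admissible* if $f$ has compact support in $(0,T)\times\bar I$. Define the real vector spaces
$$
\mathcal D=\{\chi':\chi\in C_c^\infty(I)\},\qquad \mathcal E=\mathcal D+A\mathcal D .
$$

**Lemma 4.** *$\mathcal E$ is dense in $H^k_0$ for every $k\ge0$.*

*Proof.* Suppose $\phi\in H^{-k}_0$ annihilates $\mathcal E$. Then $\phi'=0$ and $(A\phi)'=0$ on $I$. Hence both $\phi'''$ and $\mathcal H\phi'''$ vanish on $I$, and so does $\Pi_+\phi'''$.

Convolve $\Pi_+\phi'''$ with a mollifier of small support. The result is the smooth boundary value of a holomorphic function on the disc, and it vanishes on an arc. By Schwarz reflection it vanishes identically. Thus $\Pi_+\phi'''=0$. Since $\phi$ is real and has mean zero, $\phi=0$. ∎

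We combine this lemma with the identity
$$
X(w+\xi)=X(w)+A\xi-\partial_x(2w\xi+\xi^2). \tag{8}
$$
Its last term is supported in $I$ when $\xi\in\mathcal D$.

**Proposition 5.** *Let $v_0\in H^\infty_0$, $k\ge0$, $T>0$ and $\varepsilon>0$. There is an admissible $H^k$-trajectory with $v(0)=v_0$ and $\|v(T)\|_k<\varepsilon$.*

*Proof.* Multiply the uncontrolled solution starting at $v_0$ by a smooth function of time that equals $1$ near $0$ and $0$ near $T$. Call the result $\bar w$. Then $\bar w(0)=v_0$, $\bar w(T)=0$, and
$$g:=\bar w_t-X(\bar w)\in C_c((0,T);H^{k+2}_0).$$

By Lemma 4 and a partition of unity in time, $g$ can be approximated in $C([0,T];H^{k+2}_0)$ by functions $\eta+A\xi$. Here $\eta$ and $\xi$ are finite sums of products of an element of $C_c^\infty(0,T)$ and an element of $\mathcal D$. By (W), if the approximation is close enough, the solution of
$$
w_t=X(w)+\eta+A\xi,\qquad w(0)=v_0,
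$$
exists in $C([0,T];H^{k+2}_0)$ and satisfies $\|w(T)\|_k<\varepsilon$. By the equation, $w\in C^1([0,T];H^k_0)$.

Put $v=w+\xi$. By (8), $v$ solves (2) with
$$
f=\eta+\xi_t+\partial_x(2w\xi+\xi^2).
$$
This control lies in $C([0,T];H^k_0)$ and has compact support in $(0,T)\times I$. Also $v(0)=v_0$ and $v(T)=w(T)$. ∎

## 4. Exact controllability

Choose $a\in C^\infty(\mathbb T)$ that is positive on $I$, zero elsewhere, and has $[a]=1$. Define
$$
Gh=a\,(h-\langle a,h\rangle).
$$
The operator $G$ is bounded on every $H^s_0$, and its values are supported in $\bar I$. It is self-adjoint on $H^0_0$, with
$$
\langle Gh,h\rangle=\langle a,h^2\rangle-\langle a,h\rangle^2=\big[a(h-\langle a,h\rangle)^2\big]\ge0. \tag{9}
$$

**Lemma 6.** *For $z=\Psi(v)$, put $K(z)=d\Psi(v)\,G\,d\Psi(v)^{-1}-G$. For every $s>-1/2$, the map $K:H^s_0\to\mathcal L(H^s_0)$ is continuous, $K(0)=0$, and each $K(z)$ is compact.*

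*Proof.* The first two assertions follow from (B1) and (B4). For the third, we must show that the commutator $\mathcal C=[d\Psi(v),G]$ is compact on $H^s_0$. It depends continuously on $v$ in operator norm, so we may assume $v\in H^\infty_0$.

Fix $k>\max(s,1)$. The map $\mathcal R=\Psi-\Psi_0$ is $C^1$ on $H^k_0$. By (B3), it sends a neighborhood of $v$ into a bounded subset of $H^{k+1}_0$, which is precompact in $H^k_0$. The quotients $\varepsilon^{-1}(\mathcal R(v+\varepsilon h)-\mathcal R(v))$ converge to $d\mathcal R(v)h$ uniformly for $\|h\|_k\le1$. Hence $d\mathcal R(v)$ is compact on $H^k_0$.

The terms of $d\Psi_0(v)h$ containing $\partial_x^{-1}h$ are also compact. So, modulo compact operators on $H^k_0$, $d\Psi(v)$ equals
$$
h\mapsto\Pi_+(e^{-i\partial_x^{-1}v}h)+\Pi_-(e^{i\partial_x^{-1}v}h).
$$
The operator $G$ differs from multiplication by $a$ by a rank-one operator. The commutators $[\Pi_\pm,a]$ are smoothing, since their nonzero matrix entries are $\pm\hat a_{n-m}$ with $|n-m|=|n|+|m|$. Therefore $\mathcal C$ is compact on $H^k_0$, that is, $\|Q_N\mathcal C\|_{\mathcal L(H^k_0)}\to0$.

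By (B1), $\mathcal C$ is bounded on $H^\sigma_0$ for $-1/2<\sigma<s$. Interpolation gives $\|Q_N\mathcal C\|_{\mathcal L(H^s_0)}\to0$. ∎

**Proposition 7.** *Let $s>-1/2$ and $T>0$.*

*(a) From every $v_0\in H^s_0$ there is an admissible $H^s$-trajectory with $v(T)\in H^\infty_0$.*

*(b) If $\|v_0\|_s$ is sufficiently small, there is one with $v(T)=0$.*

*Proof.* Put $z_0=\Psi(v_0)$. Fix $\theta\in C_c^\infty(0,T)$ with $\theta\ge0$ and $\int\theta=1$. For $0<r\le1$, let
$$
\mathcal K_r=\big\{y:[0,T]\to H^s_0:\ y(0)=z_0,\ \ \|y(t)-y(t')\|_s\le r|t-t'|/T\big\}.
$$
For a path $y\in C([0,T];H^s_0)$, let $U_y(t)$ be the Fourier multiplier with symbol $\exp\big(i\int_0^t\Omega_n(y(t'))\,dt'\big)$. On every $H^\sigma_0$ it is unitary and strongly continuous in $t$. Define
$$
z_y=U_yy,\qquad M_y(t)=\theta(t)\,U_y(t)^{-1}\big(G+K(z_y(t))\big)U_y(t),\qquad \Gamma_y=\int_0^TM_y(t)\,dt,
$$
where the integral is taken in the strong sense.

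**Step 1: a fixed-point criterion.** Suppose that $r$, $N\ge0$ and $C_0$ satisfy the following conditions for all $y\in\mathcal K_r$:

- (C1) $\|M_y(t)\|_{\mathcal L(H^s_0)}\le C_0$ for all $t$;
- (C2) $Q_N\Gamma_y$ is invertible on $Q_NH^s_0$, with inverse of norm at most $C_0$;
- (C3) $C_0^2\,T\,\|Q_Nz_0\|_s\le r$.

We claim that there is an admissible trajectory from $v_0$ with $Q_N\Psi(v(T))=0$.

Let $\psi_y\in Q_NH^s_0$ solve $Q_N\Gamma_y\psi_y=-Q_Nz_0$, and set
$$
(\mathcal Ty)(t)=z_0+\int_0^tM_y(t')\psi_y\,dt'.
$$
By (C1)–(C3), $\mathcal T$ maps $\mathcal K_r$ into itself. Fix $\sigma\in(-1/2,s)$. The set $\mathcal K_r$ is convex. It is compact in $C([0,T];H^\sigma_0)$, by the Arzelà–Ascoli theorem and lower semicontinuity of the $H^s$ norm.

To prove that $\mathcal T$ is continuous in this topology, let $y_j\to y$. For each $t$, the symbols of $U_{y_j}(t)^{\pm1}$ converge pointwise, so these operators converge strongly on $H^\sigma_0$. Hence $z_{y_j}(t)\to z_y(t)$ in $H^\sigma_0$. By Lemma 6 at regularity $\sigma$, $M_{y_j}(t)\to M_y(t)$ strongly on $H^\sigma_0$.

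The vectors $\psi_{y_j}$ are bounded in $H^s_0$. Along a subsequence they converge in $H^\sigma_0$ to some $\psi\in Q_NH^s_0$. By (C1) and dominated convergence,
$$M_{y_j}\psi_{y_j}\to M_y\psi\qquad\text{in }L^1(0,T;H^\sigma_0).$$
Thus $Q_N\Gamma_y\psi=-Q_Nz_0$, so $\psi=\psi_y$. This argument applies to every subsequence, and therefore $\mathcal Ty_j\to\mathcal Ty$.

Schauder's theorem gives a fixed point $y$, which lies in $C^1([0,T];H^s_0)$. Put
$$
z=z_y,\qquad v=\Psi^{-1}(z),\qquad f=\theta\,G\,d\Psi(v)^{-1}U_y\psi_y .
$$
Both $v$ and $f$ belong to $C([0,T];H^s_0)$. Since $\Omega(z)=\Omega(y)$, we have in each mode
$$
z_t=i\Omega(z)z+\theta\,(G+K(z))U_y\psi_y=i\Omega(z)z+d\Psi(v)f .
$$
By Lemma 3, $(v,f)$ is a trajectory. It is admissible, and $Q_Nz(T)=U_y(T)Q_Ny(T)=0$. This proves the claim.

**Step 2: the main part of $\Gamma_y$.** The operator $\Gamma^0_y=\int_0^T\theta\,U_y^{-1}GU_y\,dt$ has matrix $G_{nm}J_{nm}(y)$, $n,m\neq0$, where
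$$
G_{nm}=\hat a_{n-m}-\hat a_n\hat a_{-m},\qquad
J_{nm}(y)=\int_0^T\theta(t)\,e^{-it(n|n|-m|m|)}e^{i\phi_{nm}(t)}\,dt .
$$
Here $\phi_{nm}$ is real, and (4) gives $|\phi_{nm}'|\le(|\mu|+\|y(t)\|_{-1/2}^2)|n-m|$.

For $n\ne m$, one integration by parts and (3) give $|J_{nm}(y)|\le C/(|n|+|m|)$. On the diagonal, $G_{nn}J_{nn}=1-|\hat a_n|^2$. Hence, for every $p$,
$$
|G_{nm}J_{nm}(y)-\delta_{nm}|\le C_p\,|n|^{-1}(1+|n-m|)^{-p}.
$$
Consequently, for every real $\tau$,
$$
\|\Gamma^0_y-\mathrm{Id}\|_{H^\tau_0\to H^{\tau+1}_0}\le C_\tau, \tag{10}
$$
uniformly for $y$ in bounded subsets of $C([0,T];H^s_0)$.

Let $\Gamma_*=\int_0^T\theta\,e^{-tA}Ge^{tA}\,dt$, which is $\Gamma^0_y$ for $y=0$. By (4),
$$|J_{nm}(y)-J_{nm}(0)|\le T|n-m|\sup_t\|y(t)\|_s^2.$$
Therefore
$$
\|\Gamma^0_y-\Gamma_*\|_{\mathcal L(H^s_0)}\le C\sup_t\|y(t)\|_s^2. \tag{11}
$$

**Step 3: proof of (a).** The set
$$\mathcal O=\{z\in H^s_0:\ |\hat z_n|=|(\hat z_0)_n|\text{ for all }n\}$$
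is compact in $H^s_0$. By Lemma 6, $K(\mathcal O)$ is a compact set of compact operators. Hence $\sup_{z\in\mathcal O}\|Q_NK(z)\|_{\mathcal L(H^s_0)}\to0$ as $N\to\infty$.

For $y\in\mathcal K_r$, the point $z_y(t)$ is within distance $r$ of $U_y(t)z_0\in\mathcal O$. Fix $r$ so small that every $K(z_y(t))$ is within $1/8$ of $K(\mathcal O)$. Then (C1) holds with some $C_0\ge2$ independent of $N$. By (10), for all large $N$,
$$
\|Q_N(\Gamma_y-\mathrm{Id})\|_{\mathcal L(H^s_0)}\le C/N+1/4\le1/2 .
$$
This gives (C2). Condition (C3) also holds for large $N$. By Step 1 we can make $\Psi(v(T))$ a trigonometric polynomial. Then $v(T)\in H^\infty_0$ by (B1).

**Step 4: proof of (b).** We first show that $\Gamma_*$ is invertible on $H^s_0$. By (10) it is a compact perturbation of the identity, and every $\psi$ in its kernel is smooth.

For such a $\psi$, put $h(t)=e^{tA}\psi$. Then $\int\theta\langle Gh,h\rangle\,dt=0$. By (9), $h(t)$ is constant on $I$ whenever $\theta(t)>0$. On that open set of times, $\langle h(t),\xi\rangle=0$ for all $\xi\in\mathcal D$. Differentiating in $t$ gives $\langle h(t),A\xi\rangle=0$. Lemma 4 yields $h(t)=0$, so $\psi=0$ and $\Gamma_*$ is invertible.

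If $\|z_0\|_s\le r$ and $y\in\mathcal K_r$, then $\|z_y(t)\|_s=\|y(t)\|_s\le2r$. By (11) and the continuity of $K$ at $0$, the operators $\Gamma_y$ are uniformly close to $\Gamma_*$ when $r$ is small. For such a fixed $r$, (C1) and (C2) hold with $N=0$ and with $C_0$ independent of $z_0$. Condition (C3) holds once $z_0$ is small enough. Step 1 then gives $v(T)=0$. ∎

**Proof of Theorem 1.** Let $v_0,v_1\in H^s_0$ correspond to $u_0,u_1$, and let $k=\max(s,0)$. Divide $[0,T/2]$ into three equal intervals.

1. On the first, Proposition 7(a) steers $v_0$ to a smooth state.
2. On the second, Proposition 5 steers that state to one that is as small as we wish in $H^k_0$.
3. On the third, Proposition 7(b), applied in $H^k_0$, steers it to $0$.

All three pieces are $H^s$-trajectories, and their controls vanish near the junctions.

The same construction with the arc $-I$ gives a trajectory $(\tilde v,\tilde f)$ from $v_1(-\cdot)$ to $0$ in time $T/2$. The vector field $X$ anticommutes with the reflection $x\mapsto-x$. So
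$$\big(\tilde v(T-t,-x),\ -\tilde f(T-t,-x)\big),\qquad T/2\le t\le T,$$
is a trajectory from $0$ to $v_1$, with control supported in $\bar I$. Concatenation proves existence. Uniqueness for $s\ge0$ is part of (W). ∎

## 5. Global rapid stabilization

We first prove decay for the auxiliary equation
$$
w_t=X(w)-Bw,\qquad B=\Lambda(G+\nu S),\qquad \Lambda=4\lambda. \tag{12}
$$
Here $\nu>0$, and $S$ is the $L^2$-orthogonal projection onto a finite-dimensional subspace of $\mathcal E$. The operator $B$ is bounded on every $H^s_0$, and is self-adjoint and nonnegative on $H^0_0$. It is not localized, but (8) will convert it into a localized feedback. Unlabelled operator norms in this section are taken on $H^0_0$.

### 5.1. A tame estimate and global existence

The following lemma uses nonlinear interpolation in the manner of Tartar [T].

**Lemma 8.** *Let $\sigma=-1/4$ and $d\in\{1,2\}$. Let $\mathcal N:(H^\sigma_0)^d\to H^\sigma_0$ be $C^\infty$ and commute with translations. Suppose that $\mathcal N$ and its differential vanish at $0$. Then for $s\ge0$ and $u\in(H^s_0)^d$ with $\|u\|\le R$,*
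$$\|\mathcal N(u)\|_s\le C_{s,R}\,\|u\|\,\|u\|_s .$$

*Proof.* The ball $\{\|u\|\le R\}$ is convex and compact in $(H^\sigma_0)^d$. So each derivative of $\mathcal N$ is bounded on it, and the first derivative at $u$ has norm at most $C\|u\|$.

Fix an integer $k>s-\sigma$. Let $u$ be a trigonometric polynomial in the ball. Differentiate the identity $\mathcal N(u)(\cdot+\tau)=\mathcal N(u(\cdot+\tau))$ $k$ times in $\tau$. This expresses $\partial_x^k\mathcal N(u)$ as a linear combination of the terms
$$
d^p\mathcal N(u)[\partial_x^{k_1}u,\dots,\partial_x^{k_p}u],\qquad k_i\ge1,\quad k_1+\dots+k_p=k.
$$
By interpolation, $\prod_i\|u\|_{\sigma+k_i}\le\|u\|_\sigma^{p-1}\|u\|_{\sigma+k}$. Hence $\|\mathcal N(u)\|_{\sigma+k}\le C\|u\|\,\|u\|_{\sigma+k}$.

For dyadic $N\geq1$, put $\Delta_N=P_N-P_{N/2}$. For general $u$ in the ball,
$$
\begin{aligned}
\|\Delta_N\mathcal N(u)\|_\sigma
&\le\|\mathcal N(u)-\mathcal N(P_Nu)\|_\sigma+CN^{-k}\|\mathcal N(P_Nu)\|_{\sigma+k}\\
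&\le C\|u\|\sum_{N'\text{ dyadic}}\min\big(1,(N'/N)^k\big)\|\Delta_{N'}u\|_\sigma .
\end{aligned}
$$
Multiply by $N^{s-\sigma}$ and take the $\ell^2$ norm in $N$. Since $0<s-\sigma<k$, Young's inequality gives the result. ∎

Apply Lemma 8 to $\Psi-\mathrm{Id}$, to $\Psi^{-1}-\mathrm{Id}$, and to $(w,h)\mapsto d\Psi(w)h-h$. The hypotheses hold by (B1) and (B4). In particular, for $z=\Psi(w)$ with $\|z\|=\|w\|\le R$,
$$
C_{s,R}^{-1}\|w\|_s\le\|z\|_s\le C_{s,R}\|w\|_s. \tag{13}
$$
By Lemma 3, $(w,-Bw)$ is a trajectory exactly when
$$
z_t=(A-B)z+\rho(z),\qquad \rho(z)=-ib(z)z-(d\Psi(w)-\mathrm{Id})Bw+B(z-w). \tag{14}
$$
The map $\rho$ is locally Lipschitz on $H^s_0$ for $s\ge0$. By (4) and Lemma 8,
$$
\|\rho(z)\|_s\le C\|z\|\,\|z\|_s\qquad\text{for }\|z\|\le R. \tag{15}
$$
Here $C$ depends only on $s$, $R$, and upper bounds for the norms of $B$ on $H^0_0$ and $H^s_0$.

Thus (14) is locally well posed in $H^s_0$. By (7), $\|z\|=\|w\|$ is nonincreasing. By (15) and Gronwall's lemma, $z$ and $\rho(z)$ stay bounded in $H^s_0$ on bounded time intervals. Duhamel's formula then gives a limit in $H^s_0$ at any finite endpoint, so the solution continues past it.

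Hence (12) has a global continuous flow on every $H^s_0$, $s\ge0$. For $H^2$ data the solution lies in $C_tH^2\cap C^1_tL^2$. It is unique in that class, because every solution in that class is an $H^0$-trajectory.

### 5.2. Choice of parameters

Let $\varphi\in H^\infty_0$ be defined by $\varphi'=1-a$. We choose the parameters in the following order.

First set
$$\nu_0=8\|G\|^2+2\|\varphi'\|^2+2,\qquad \beta=\Lambda(\|G\|+\nu_0+1).$$
We allow any $\nu\in[\nu_0,\nu_0+1]$. Then $\|B\|\le\beta$ for every choice of $S$. Let $C_1\geq1$ be a constant for (15) with $s=0$ and $R=1$, valid for all such $B$. Put $\delta=\min(1,\Lambda/(12C_1))$.

Next, for an integer $N>2|\mu|$, define an operator $Y$ by its Fourier matrix:
$$
Y_{nm}=\frac{\hat a_{n-m}}{i(\ell_m-\ell_n)}\quad\text{if }n\ne m\text{ and }|n|,|m|>N,\qquad Y_{nm}=0\quad\text{otherwise.}
$$
By (3), the denominators have modulus at least $N/2$, so $\|Y\|\le C/N$. The operator $Y$ is real and self-adjoint, and
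$$
YA-AY=Q_N(a-1)Q_N .
$$
Fix $N$ so large that
$$
\Lambda\|Y\|\le\tfrac14,\qquad \|Q_Na\|^2+2\beta\|Y\|\le\tfrac18. \tag{16}
$$

Finally, choose $S$ so that
$$
(\nu_0+1)\|(\mathrm{Id}-S)P_N\|^2\le\tfrac18,\qquad
\|(\mathrm{Id}-S)\varphi'\|\le\tfrac12,\qquad
\|(\mathrm{Id}-S)A\varphi\|\le\tfrac\delta8. \tag{17}
$$
This only requires approximating finitely many vectors, so it is possible by Lemma 4.

### 5.3. Decay

**Proposition 9.** *With these choices, all solutions of (12) satisfy*
$$\|w(t)\|\le Ce^{-\lambda t}\|w(0)\|,$$
*with $C$ independent of $w(0)$. If $s\ge0$ and $\|w(0)\|\le R$, then $\|w(t)\|_s\le C_{s,R}\,e^{-\lambda t}\|w(0)\|_s$.*

*Proof.* By continuity of the flow, we may assume $w(0)\in H^\infty_0$.

**Step 1: the region $\|w\|\ge\delta$.** Put
$$E=\|w\|^2,\qquad q=\langle Bw,w\rangle=-\dot E/2,\qquad p=\langle\varphi,w\rangle.$$
Then
$$
\dot p=\langle\varphi',w^2\rangle-\langle A\varphi,w\rangle-\langle\varphi,Bw\rangle .
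$$
By (17), $\langle\varphi',w\rangle^2\le2\|\varphi'\|^2\|Sw\|^2+E/2$. Since $\langle a,w\rangle=-\langle\varphi',w\rangle$, identity (9) gives
$$
\langle\varphi',w^2\rangle=E-\langle Gw,w\rangle-\langle\varphi',w\rangle^2\ge\frac E2-\frac q\Lambda .
$$
We have $\|Sw\|^2\le q/\Lambda$ and $\|Bw\|^2\le\beta q$. So by (17), when $E\ge\delta^2$,
$$
|\langle A\varphi,w\rangle|+|\langle\varphi,Bw\rangle|\le\frac\delta8\sqrt E+C_2\sqrt q\le\frac E4+\frac{2C_2^2\,q}{E},
$$
with $C_2$ independent of $w$. Combining these inequalities and dividing by $E$, we get
$$
\frac14\le\frac{\dot p}{E}-\frac{\dot E}{2\Lambda E}-C_2^2\frac{\dot E}{E^2}. \tag{18}
$$

Suppose $E(t)\ge\delta^2$. Since $E$ is nonincreasing and $|p|\le\|\varphi\|\sqrt E$, integration by parts gives
$$
\int_0^t\frac{\dot p}{E}\,dt'=\Big[\frac pE\Big]_0^t+\int_0^t\frac{p\dot E}{E^2}\,dt'\le\frac{4\|\varphi\|}{\delta}.
$$
Integrating (18) therefore yields
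$$
\frac t4\le\frac1{2\Lambda}\log\frac{E(0)}{E(t)}+\frac{4\|\varphi\|}\delta+\frac{C_2^2}{\delta^2}.
$$
Hence $\|w(t)\|\le Ce^{-\lambda t}\|w(0)\|$ as long as $\|w(t)\|\ge\delta$, with $C$ independent of $w(0)$.

**Step 2: the region $\|w\|\le\delta$.** For $z=\Psi(w)$, set
$$V=\tfrac12\|z\|^2+\Lambda\langle Yz,z\rangle.$$
By (16), $\frac14\|z\|^2\le V\le\frac34\|z\|^2$. Write $z_l=P_Nz$ and $z_h=Q_Nz$. Equation (14) gives
$$
\frac{\dot V}\Lambda=-\langle Gz,z\rangle-\nu\|Sz\|^2+\langle(a-1)z_h,z_h\rangle-2\langle YBz,z\rangle+\frac1\Lambda\langle\rho(z),z+2\Lambda Yz\rangle .
$$
We estimate the first three terms. By (9) and the Cauchy–Schwarz inequality,
$$
-\langle Gz,z\rangle\le-\langle Gz_h,z_h\rangle+\tfrac14\|z_h\|^2+4\|G\|^2\|z_l\|^2,
$$
$$
\langle(a-1)z_h,z_h\rangle\le\langle Gz_h,z_h\rangle-\|z_h\|^2+\|Q_Na\|^2\|z\|^2 .
$$
Since $z_l=P_NSz+P_N(\mathrm{Id}-S)z$, condition (17) gives
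$$
-\nu\|Sz\|^2\le-\tfrac\nu2\|z_l\|^2+\tfrac18\|z\|^2 .
$$
The last two terms of $\dot V/\Lambda$ are together at most $\big(2\beta\|Y\|+\frac18\big)\|z\|^2$, by the choice of $\delta$.

Adding these bounds, and using (16) and $\nu/2\ge4\|G\|^2+1$, we obtain
$$
\dot V\le-\tfrac38\Lambda\|z\|^2\le-2\lambda V .
$$
So if $\|w(t_1)\|\le\delta$, then $\|w(t)\|\le\sqrt3\,e^{-\lambda(t-t_1)}\|w(t_1)\|$ for $t\ge t_1$. Together with Step 1, this proves the $L^2$ estimate.

**Step 3: higher norms.** The computation of Step 2 with $\rho=0$ shows that $\|e^{t(A-B)}\|\le\sqrt3\,e^{-\lambda t}$. For each integer $k\geq1$, the domain of $(A-B)^k$ is $H^{2k}_0$, and its graph norm is equivalent to $\|\cdot\|_{2k}$. Commuting $(A-B)^k$ with the semigroup and interpolating gives
$$\|e^{t(A-B)}\|_{\mathcal L(H^s_0)}\le C_se^{-\lambda t},\qquad s\ge0.$$
By (14) and (15),
$$
e^{\lambda t}\|z(t)\|_s\le C_s\|z(0)\|_s+C_{s,R}\int_0^t\|z(t')\|\;e^{\lambda t'}\|z(t')\|_s\,dt'.
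$$
The $L^2$ estimate gives $\int_0^\infty\|z\|\,dt\le CR/\lambda$. Gronwall's lemma and (13) finish the proof. ∎

### 5.4. Proof of Theorem 2

Let $(e_j)$ be an orthonormal basis of the range of $S$. Write $e_j=\eta_j+A\xi_j$ with $\eta_j,\xi_j\in\mathcal D$. Define
$$
Ww=-\Lambda\nu\sum_j\langle w,e_j\rangle\eta_j,\qquad Zw=-\Lambda\nu\sum_j\langle w,e_j\rangle\xi_j .
$$
These operators have finite rank, act on all distributions, and take values in $\mathcal D$. They satisfy
$$
-B=-\Lambda G+W+AZ. \tag{19}
$$

The determinant $\det\big(\delta_{ij}-\Lambda\nu\langle\xi_j,e_i\rangle\big)$ is a polynomial in $\nu$ that equals $1$ at $\nu=0$. Choose $\nu\in[\nu_0,\nu_0+1]$ where it does not vanish. Then $\mathrm{Id}+Z$ is an isomorphism of every $H^s_0$.

With $w=(\mathrm{Id}+Z)^{-1}v$, define
$$
F(v)=-\Lambda Gw+Ww+Z\big(X(w)-Bw\big)+\partial_x\big(2w\,Zw+(Zw)^2\big).
$$
Every term has mean zero and is supported in $\bar I$. The map $F$ is the sum of a linear and a quadratic map. It is continuous from $H^s_0$ to $H^{s-1}_0$ for $s\ge0$, because $X:H^0_0\to H^{-2}_0$ is continuous and $Z$ is smoothing.

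By (8) and (19),
$$
X(v)+F(v)=(\mathrm{Id}+Z)\big(X(w)-Bw\big).
$$
So the linear isomorphism $v=(\mathrm{Id}+Z)w$ conjugates (12) to the closed-loop equation $v_t=X(v)+F(v)$. Assertion (i) follows from Section 5.1, and assertions (ii) and (iii) follow from Proposition 9. Undoing the change of variables of Section 2 gives Theorem 2. ∎
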